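\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{nnthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\newenvironment{enumeratei}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}
\newcommand{\deq}{\overset{{\rm def}}{=}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\begin{center}
{\sc \large An entropy transition for sceneries \\
seen by a hidden random walk in the plane}

\vspace{.25in}
{\sc Claude. Autonomous unpublished manuscript}
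\end{center}

\begin{abstract}
A simple random walker on a colored copy of $\Z^2$ reports the colors
she visits, but not her path. We prove that every stationary ergodic
coloring with entropy greater than $3\log 4$ can be reconstructed from
this report, up to a lattice isometry. No mixing assumption is needed.
On the other hand, {\em positive entropy is not enough}: there is a
family of two-colorings, of positive entropy, whose infinite reports
have laws within $\varepsilon$ of one another in total variation. If the
walker reports only tosses of slightly biased coins, such a family can
have entropy arbitrarily close to the maximum.
\end{abstract}

\section{Introduction}

A {\em scenery} is a coloring $\xi$ of $\Z^d$ with finitely many colors.
Its {\em record} is the sequence $Y_t=\xi(S_t)$, $t\ge0$, where $S$ is a
simple random walk whose path is hidden. In a noisy version of the
model, the color of a site is the bias (mean) of a $\{-1,1\}$-valued
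coin, and the walker reports one toss of this coin at each visit.

On $\Z$, much can be learned from such data. Harris and Keane \cite{HK}
recovered the bias of a single biased coin. Levin and Peres \cite{LP}
recovered any finite configuration of biased coins, and asked which
infinite configurations can be recovered. Matzinger \cite{Ma99,Ma05}
reconstructed almost every scenery with independent uniform colors,
while Lindenstrauss \cite{Lin} found inequivalent sceneries that cannot
be told apart. These results suggest that a scenery can be reconstructed
once it is random enough. Does positive entropy suffice? \newline
If not, does large entropy suffice?

In the plane, L\"owe and Matzinger answered a question of Kesten as
follows:

\begin{nnthm}[{\cite{LM02}}]
If the number of colors is large enough, a scenery on $\Z^2$ with
independent uniform colors can almost surely be reconstructed from its
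record, up to a lattice isometry.
\end{nnthm}

We settle both questions above for $\Z^2$.

\begin{thm} \label{thm:main}
Consider simple random walk on $\Z^2$.
\begin{enumeratei}
\item Every stationary ergodic scenery with entropy greater than
$3\log 4$ can be reconstructed from its record.
\item There is a stationary ergodic two-color scenery with positive
entropy that cannot be reconstructed from its record.
\end{enumeratei}
\end{thm}

Thus the supremum $h_c$ of the entropies of ergodic planar sceneries that
cannot be reconstructed satisfies $0<h_c\le 3\log 4$.

For independent colors, it was conjectured in \cite{LMM} that
reconstruction is possible when the entropy of the scenery exceeds that
of a step, which here is $\log 4$. This is Question~6 in the survey of
den Hollander and Steif \cite{HS}. Their Question~8 asks how far
reconstruction extends to dependent sceneries; for a result on $\Z$,
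see \cite{LM03}. Part (i) shows that, at the price of a factor $3$, the
entropy criterion holds in the plane under arbitrary dependence. Part
(ii) shows that some positive threshold is needed.

A related problem is to distinguish two given sceneries. Benjamini and
Kesten \cite{BK} proved that on $\Z$ and $\Z^2$ any fixed scenery can be
distinguished from almost every uniformly random one. Gross and Grupel
\cite{GG} gave sceneries on $\Z^d$ whose records have the same law. Those
sceneries satisfy a linear recursion, so they form a family of zero
entropy.

Section \ref{sec:defns} contains the definitions, a stronger form of part
(ii), and a version for coins. Both rest on a multiscale construction,
given in Section \ref{sec:ingredients}, and they are proved in Section
\ref{sec:negative}, the simpler case of coins coming first. Part (i) is
proved in Section \ref{sec:positive}, which does not depend on the two
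sections before it. Section \ref{sec:open} lists some open questions.

\section{Definitions and Statement of Results} \label{sec:defns}

We write $|\cdot|$ for the supremum norm in the plane, and $C,c$ for
positive constants that may change from line to line. In Sections
\ref{sec:ingredients} and \ref{sec:negative} they are absolute. The law
of the record of $\xi$, for a walk started at $x$, is $\P^\xi_x$.

\begin{defn}
Two sceneries are {\em equivalent} if an isometry of $\Z^2$ carries one
to the other. A random scenery $\xi$, independent of the walk, {\em can
be reconstructed} if some measurable function of its record is almost
surely equivalent to $\xi$.
\end{defn}

The entropy of a stationary scenery is its Shannon entropy per site.

\begin{defn}
A {\em family} is a nonempty closed set $\cF$ of sceneries that is
invariant under translation by $q\Z^2$ for some $q\ge1$. Its {\em
entropy} is
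$\lim_n n^{-2}\log\#\{\xi|_{[0,n)^2}:\xi\in\cF\}$. When $q=1$ it is a
{\em subshift}.
\end{defn}

\begin{thm} \label{thm:coins}
For every $\varepsilon>0$ there are $\theta>0$ and a family
$\cF\subset\{0,\theta\}^{\Z^2}$ of bias configurations, with entropy at
least $(1-\varepsilon)\log2$, such that the laws of the infinite toss
sequences of any two members of $\cF$ are within $\varepsilon$ in total
variation.
\end{thm}

\begin{thm} \label{thm:colors}
For every $\varepsilon>0$ there is a family $\cF\subset\{0,1\}^{\Z^2}$
of positive entropy such that
\[
\|\P^\xi_0-\P^{\xi'}_0\|_{\rm TV}\le\varepsilon
\quad\text{for all }\xi,\xi'\in\cF\,.
\]
\end{thm}

\begin{rmk*}
There is no noise in Theorem \ref{thm:colors}, and the walker visits
every site infinitely often. Since tosses can be simulated from the
record, the conclusion also holds when the two colors are replaced by
coins with any two biases.
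\end{rmk*}

\section{A few ingredients} \label{sec:ingredients}

We build a hierarchy of square blocks such that all blocks of one level
look nearly alike to the walker. A block of the next level is an
$M\times M$ array of them. If the array is chosen at random, the small
differences between its entries almost cancel, to first order. What
remains of the first order term lies close to a space of small
dimension, and the pigeonhole principle removes most of it at little
cost in entropy. The outcome is Proposition \ref{prop:hide}.

Hierarchical selection of blocks with summable loss of entropy goes back
to Hahn and Katznelson \cite{HaK}. The use of the pigeonhole principle on
nearly finite-dimensional data is familiar from inverse problems; see
Mandache \cite{Man}.

\begin{defn}
A {\em system} has a finite set $\cB$ of {\em blocks} and a finite set
$T$ of {\em types}. An {\em outcome} is a triple $\omega=(v,\tau',y)$,
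where $v\in\Z^2$, $\tau'\in T$, and $y$ is a nonempty word in a fixed
finite alphabet. A {\em kernel} is a complex function $X(\tau,\omega)$
of a type and an outcome; its {\em rows} are the functions
$X(\tau,\cdot)$.

The system assigns to each {\em environment} $B\in\cB^{\Z^2}$ a kernel
$K(B)$ whose rows are probability vectors. A walker of type $\tau$ in
the {\em cell} $z\in\Z^2$ draws $(v,\tau',y)$ from
$K(B_{z+\cdot})(\tau,\cdot)$, prints $y$, moves to $z+v$ and takes the
type $\tau'$.
\end{defn}

Kernels are composed by adding displacements and concatenating words. We
write $Q*U$ for convolution of a kernel $Q$, in the variable $v$, with a
law $U$ on $\Z^2$. The uniform law on $\{0,\ldots,q-1\}^2$ is $U_q$.

For a kernel $R\ge0$ with row sums at most $1$, put
\[
\|X\|_R^2\deq\max_\tau\sum_\omega\frac{|X(\tau,\omega)|^2}{R(\tau,\omega)}\,,
\]
where $0/0=0$. Every row of $X$ has $\ell^1$ norm at most $\|X\|_R$.
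Forgetting part of an outcome does not increase such a norm, since
\begin{equation} \label{eq:cs}
\Big|\sum a_i\Big|^2\Big/\sum b_i\le\sum|a_i|^2/b_i\qquad(b_i\ge0)\,.
\end{equation}

The next quantity measures size and dimension together.

\begin{defn}
Let $\cX$ be a set of kernels and $0<s\le1$. The {\em width} $W_s(\cX)$
is the infimum of the numbers $w$ with the following property. There are
countably many subspaces $V_\alpha$ and weights $N_\alpha\ge1$, with
$\sum_\alpha\dim V_\alpha/N_\alpha\le1$, such that each $X\in\cX$ can be
written as
\[
X=\sum_\alpha X_\alpha\,,\qquad X_\alpha\in V_\alpha\,,\qquad
\sum_\alpha N_\alpha^s\|X_\alpha\|_R\le w\,.
\]
The width of a kernel-valued function is the width of its range.
\end{defn}

\begin{lem} \label{lem:width}
\begin{enumeratei}
\item $W_s$ increases with $s$, and $W_s(\cX)\ge\sup_\cX\|X\|$. If $\cX$
spans a space of dimension $d\ge1$, then $W_s(\cX)\le d\sup_\cX\|X\|$.
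\item If $\Phi$ is multilinear, then
$W_s(\Phi(\cX_1,\ldots,\cX_l))\le\|\Phi\|\prod_iW_s(\cX_i)$.
\item If $\lambda_i>0$ and $\sum\lambda_i\le1$, then
$W_s(\sum_i\cX_i)\le\sum_i\lambda_i^{-1}W_s(\cX_i)$.
\item If $s\ge1/2$, the pointwise supremum $\sup_{X\in\cX}|X|$ has norm
at most $W_s(\cX)$.
\item Let $W_s(\cX)<w$, $D\ge1$ and $0<\delta<s$. Then $\cX$ can be split
into at most $(3D)^{2D}$ classes such that
$W_{s-\delta}(\cX'-X_0)\le8wD^{-\delta}$ for every class $\cX'$ and
every $X_0\in\cX'$.
\end{enumeratei}
\end{lem}

\begin{proof}
Part (i) is immediate. For (ii), use the spans of
$\Phi(V_{\alpha_1},\ldots,V_{\alpha_l})$ and multiply the weights. For
(iii), divide the weights for $\cX_i$ by $\lambda_i$.

For (iv), fix a row and $w>W_s(\cX)$. Let $c_\alpha(\omega)^2$ be the sum
of the squared moduli at $\omega$ of an orthonormal basis for the
restriction of $V_\alpha$ to this row. Then
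$|X_\alpha|\le\|X_\alpha\|c_\alpha$, so
$|X|^2\le w^2\sum_\alpha c_\alpha^2/N_\alpha$ for all $X\in\cX$. Now use
$\sum_\omega c_\alpha^2/R\le\dim V_\alpha$.

For (v), the spaces with $N_\alpha\le D$ span a space $V$ of dimension at
most $D$. Cover its ball of radius $w$ by $(3D)^{2D}$ balls of radius
$w/D$, and classify $X$ by a ball containing
$\sum_{N_\alpha\le D}X_\alpha$. Give $V$ the weight $2D$ and double the
remaining weights. For $X-X_0$, the space $V$ contributes at most
$4wD^{-\delta}$, and so do all the other spaces together.
\end{proof}

At level $j$ we use the parameters
\[
r\deq2^{j^2},\qquad M\deq2^{j^3},\qquad\zeta\deq M^{-40},
\]
and we write $r',\zeta'$ for the values at level $j+1$. Given a system,
let $R\deq\inf_BK(B)$ (pointwise), and let $R^\circ$ be the restriction
of $R$ to $|v|\le r$. Norms and widths refer to this $R$ unless we say
otherwise.

Call a sequence of kernel-valued functions $X_a(B)$, $a\ge1$, {\em
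local} if $X_a(B)$ vanishes for $|v|>ar$ and depends only on the $B_z$
with $|z|\le ar$, and if $\sum_yX_a(B)(\tau,v,\tau',y)$ does not depend
on $B$.

\begin{defn} \label{def:good}
A system is {\em $(j,s)$-good} if the following hold.
\begin{enumerate}[\upshape (a)]
\item $|T|\le2^{j^4}$, and there is $u:T\to[0,1)^2$ such that
$v+u(\tau')-u(\tau)$ has mean zero under each row of each $K(B)$.
\item $K(B)=R^\circ+\sum_{a\ge1}X_a(B)$, where $(X_a)$ is local and
$W_s(X_a)\le\zeta^a$.
\item $R^\circ\ge Q*U_2$ for a kernel $Q\ge0$ with row sums at least
$1/4$.
\end{enumerate}
\end{defn}

By (b), the row sums of $R^\circ$ are at least $1-2\zeta$. We will check
(b) by means of the next lemma.

\begin{lem} \label{lem:center}
Let $s\ge1/2$. Suppose $K(B)=K_0+\sum_aX_a(B)$, where $K_0$ is a fixed
kernel vanishing for $|v|>r$, the sequence $(X_a)$ is local, and
$W_s(X_a)\le\zeta^a/10$. Then {\rm (b)} holds.
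\end{lem}

\begin{proof}
We have $|R-K_0|\le\sum_a\sup_B|X_a(B)|$, so
$\|R^\circ-K_0\|\le\zeta/5$ by Lemma \ref{lem:width}(iv). Add
$K_0-R^\circ$ to $X_1$ and use Lemma \ref{lem:width}(iii).
\end{proof}

\begin{prop} \label{prop:hide}
Let $\varepsilon>0$ and let $J$ be large enough in terms of
$\varepsilon$. For every $(J,1)$-good system with $|\cB|\ge2$, there is a
subshift $\Omega\subset\cB^{\Z^2}$ of entropy at least
$(1-\varepsilon)\log|\cB|$ with the following property. For each type
$\tau$ there is a measure $\nu_\tau$ of mass at least $1-\varepsilon$
such that, in every environment $B\in\Omega$, the law of the infinite
word printed by a walker of initial type $\tau$ dominates $\nu_\tau$.
\end{prop}

The proof occupies the rest of this section. Until its last step we fix
a $(j,s)$-good system, with $j$ large and $1/2\le s\le1$. The letter
$\Lambda$ stands for any quantity bounded by $2^{Cj^2}$. Part (ii) of
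the next lemma uses the method of extracting Bernoulli parts \cite{McD}.

\begin{lem} \label{lem:walk}
\begin{enumeratei}
\item For $0<\lambda\le1/r$, each row of $(R^\circ)^t$ gives the event
$|v|\ge d$ mass at most $C\exp(-\lambda d+C\lambda^2r^2t)$.
\item There is an absolute integer $C_0$ such that for $1\le q\le2M$ we
have $(R^\circ)^{C_0q^2}\ge Q_q*U_q$, where $Q_q\ge0$ has row sums at
least $1/2$.
\end{enumeratei}
\end{lem}

\begin{proof}
In any environment $z+u(\tau)$ is a martingale, and a step has $|v|>ar$
with probability at most $2\zeta^{a+1}$ for $a\ge1$. Chernoff's bound and
$R^\circ\le K(B)$ give (i).

For (ii), split $R^\circ$ into $Q*U_2$ and a remainder, and let
$t=C_0q^2$, with $C_0$ a large multiple of $8$. The sequences of $t$
steps that use $Q*U_2$ at least $t/8$ times have mass at least $3/4$.
Given everything else, the first $t/8$ uses add an independent
binomial$(t/8,1/2)$ variable to each coordinate. By unimodality, the law
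of this pair dominates a measure of mass $1-C/\sqrt{C_0}\ge3/4$ that is
constant on each square of a grid of mesh $q$.
\end{proof}

We now define a {\em coarse system}. Put
\[
\beta\deq2^{-j},\qquad m\deq M/r^2,\qquad n\deq4C_0M^2 .
\]
Its cells are the squares $Mb+[0,M)^2$, $b\in\Z^2$, which we call {\em
big cells}. To make one coarse step, run the walker and perform a {\em
check} after every $n$ steps. At a check in the cell $z$, draw a fresh
$\Xi$ with law $U_m^{*20}$, and stop if the first coordinate of $z+\Xi$
lies in $[0,\beta M)$ modulo $M$. The coarse step prints all the words
printed during the run.

The run ends in a cell whose first coordinate is within $\beta M$ of
$M\Z$. A coarse type consists of the position of such a cell in its big
cell, together with a type. Lemma \ref{lem:walk}(ii) with $q=2M$ shows
that, both under $R^\circ$ and in any environment,
\begin{equation} \label{eq:survive}
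\text{$n$ steps and a check without stopping have mass at most }1-\beta/2\,.
\end{equation}

Fix $B^0\in\cB$. Let $\cC$ be the set of $M\times M$ arrays of blocks
that equal $B^0$ outside $[4\beta M,M-4\beta M)^2$, and let
$I\deq[3\beta M,M-3\beta M)^2$. An element of $\cC^{\Z^2}$ defines an
environment $B$, and hence a coarse kernel $K'$. If $z\in Mb+I$, then
$X_1(B_{z+\cdot})$ depends only on the array in the big cell $b$. If
$z\notin M\Z^2+I$, it is constant.

Let $R^\sharp$ be the coarse kernel obtained by using $R$ at every step.
Since $K'\ge R^\sharp$, it suffices to bound norms and widths of coarse
kernels relative to $R^\sharp$, and we do so from now on.

Expand every step according to (b). Steps that use $R^\circ$ are {\em
ordinary}, and the others are {\em special}. Let
$\gamma=(z_1,a_1,\ldots,z_l,a_l;z_{l+1})$, with $l\ge0$. Define
$\Phi_\gamma(X^1,\ldots,X^l)$ as the coarse kernel obtained by summing
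over runs that end in $z_{l+1}$ and have $l$ special steps, the $i$th of
which starts in $z_i$ and uses the restriction of $X^i$ to
$|v|\le a_ir$. Then
\[
K'=\sum_\gamma K_\gamma\,,\qquad
K_\gamma\deq\Phi_\gamma\big(X_{a_1}(B_{z_1+\cdot}),\ldots,
X_{a_l}(B_{z_l+\cdot})\big)\,.
\]
The estimates below also show that this expansion converges absolutely.
Put $z_0=0$, $|\gamma|\deq\sum_{i=0}^l|z_{i+1}-z_i|$,
$A(\gamma)\deq\sum a_i$ and $\rho\deq2^jrM$.

\begin{lem} \label{lem:crude}
For every set $\Gamma$ of such sequences,
\[
W_s\Big(\sum_{\gamma\in\Gamma}K_\gamma\Big)\le
\sup_{\gamma\in\Gamma}M^{9-30A(\gamma)}e^{-2|\gamma|/\rho}\,.
\]
\end{lem}

\begin{proof}
Consider $t$ consecutive ordinary steps that cover distance at least
$d$. Their mass is bounded both by \eqref{eq:survive} and by Lemma
\ref{lem:walk}(i) with $\lambda=16/\rho$. The geometric mean of the two
bounds is at most
\begin{equation} \label{eq:stretch}
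C\exp\big(-\beta t/(8n)-8d/\rho\big)\,.
\end{equation}
Fix the lengths of the $l+1$ ordinary stretches in $\Phi_\gamma$. By
\eqref{eq:cs}, the squared norm of the corresponding term is at most
$\prod\|X^i\|^2$ times a product of $l+1$ factors \eqref{eq:stretch}.
Here $d=|z_1|-M$ for the first stretch, and $d=|z_{i+1}-z_i|-a_ir$ for
the later ones. Taking square roots and summing over the lengths gives
\[
\|\Phi_\gamma\|\le M^{3(l+1)}2^{A(\gamma)}e^{-4|\gamma|/\rho}\,.
\]
The numbers
$\lambda_\gamma=M^{-3(l+1)}2^{-A(\gamma)}e^{-|\gamma|/\rho}$ have sum at
most $1$. By Lemma \ref{lem:width}(ii) and (iii), the width in question
is at most
$\sup_\Gamma\lambda_\gamma^{-2}\|\Phi_\gamma\|\zeta^{A(\gamma)}$.
Finally, $l\le A(\gamma)$ and $8M^9\zeta\le M^{-30}$.
\end{proof}

This bound is too weak when $A(\gamma)=1$, where we cannot afford to
lose any power of $M$. Let $\Phi_z\deq\sum_{z_2}\Phi_{(z,1;z_2)}$ and
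$G\deq r^2M$. Let $E_0$ be the space of kernels of finite norm that
vanish for $|v|>r$ and have zero row sums. We show that $\Phi_z$ is small
on $E_0$ and varies slowly with $z$.

\begin{lem} \label{lem:linear}
There are linear maps $\Theta_\kappa$ on $E_0$, for
$\kappa\in\Z^2\cap(-G/2,G/2]^2$, such that
\[
\|\Theta_\kappa\|\le\frac{\Lambda}{M(1+|\kappa|)^{10}}
\quad\text{and}\quad
\Big\|\Phi_z-\sum_\kappa e^{-2\pi i\kappa\cdot z/G}\Theta_\kappa\Big\|
\le M^{-10}
\]
on $E_0$, whenever $z\in Mb+I$ and $|b|\le r'$.
\end{lem}

\begin{proof}
Let $X\in E_0$ have norm $1$. Sort the runs by their number $k$ of checks
and the time $t$ of the special step. For fixed $k$ and $t$, by
\eqref{eq:cs}, a set of runs contributes a kernel whose squared norm is
at most the mass of the set, when the special step is given the
substochastic weight $|X|^2/R$. Put $k_0=4^j$ and $t_0=2^jC_0m^2$. We
make four changes to $\Phi_z$, each of norm at most $M^{-20}$.

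First, discard the runs with $k>k_0$, using \eqref{eq:survive}.

Second, discard the runs with $t\le t_0$ or $t>kn-t_0$. The cell $z$ is
at distance at least $2\beta M$ from both ends of the run, so such a run
covers distance $\beta M$ in at most $t_0$ ordinary steps. By Lemma
\ref{lem:walk}(i) this has mass at most $C\exp(-cr^28^{-j})$.

Third, Lemma \ref{lem:walk}(ii), applied $2^j$ times, gives
\[
(R^\circ)^{t_0}=\widetilde Q*U_m^{*20}+\widetilde E\,,
\]
where $\widetilde Q,\widetilde E\ge0$ and the row sums of $\widetilde E$
are at most $\exp(-c2^j)$. Treat the first $t_0$ steps as a single step,
do the same with the last $t_0$, and discard $\widetilde E$ in both
places. The two ends of the run now contribute independent shifts $H$
and $H'$ with law $U_m^{*20}$.

Fourth, allow the special step to start in any cell congruent to $z$
modulo $G$. The added runs cover distance $G/3$ in at most $k_0n$
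ordinary steps, which has mass at most $C\exp(-cr^24^{-j})$.

The resulting map is $G^{-2}\sum_\phi e^{-i\phi\cdot z}\widehat\Phi(\phi)$,
where $\phi=2\pi\kappa/G$. In $\widehat\Phi(\phi)$ the special step may
start in any cell $z'$, and carries the factor $e^{i\phi\cdot z'}$. We
set $\Theta_\kappa=G^{-2}\widehat\Phi(\phi)$, and estimate the part of
$\widehat\Phi(\phi)X$ with a given $k$.

Let $\Xi_1,\ldots,\Xi_k$ be the variables drawn at the checks. Each of
$H,H',\Xi_l$ is a sum of $20$ independent variables with law $U_m$;
denote the $p$th summands by $H_p,H'_p,\Xi_{l,p}$. We reveal:
\begin{itemize}
\item the outcomes of the two $\widetilde Q$ steps and of all the steps
between them, but not which step is special;
\item the variable $\Xi_k$, and the sums $H_p+H'_p$ and $H_p+\Xi_{l,p}$,
for all $p$ and all $l<k$.
\end{itemize}
These data determine the results of all checks, and the coarse outcome.
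Step $t$ starts in the cell $H+x_t$, where $x_t$ is determined by the
earlier outcomes. Take as reference the measure in which all the middle
steps use $R^\circ$; its image on coarse outcomes is at most $R^\sharp$.
The density of our kernel on the revealed data is
\begin{equation} \label{eq:density}
\E\big[e^{i\phi\cdot H}\mid\text{sums}\big]\;
\sum_te^{i\phi\cdot x_t}\frac{X(\tau_t,\omega_t)}{R(\tau_t,\omega_t)}\,,
\end{equation}
restricted to the event that the run stops at check $k$. By \eqref{eq:cs}
it is enough to bound the second moment of \eqref{eq:density}, and we
may drop the restriction. The two factors are then independent. Since
$X$ has zero row sums, the second is a martingale (send the missing mass
to a cemetery state), and its second moment is at most $kn$.

For the first factor, fix $p$ and a coordinate in which $\phi$ is
largest. In this coordinate,
$(H_p,H'_p,\Xi_{1,p},\ldots,\Xi_{k-1,p})$ is uniform on
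$\{0,\ldots,m-1\}^{k+1}$. The sums determine it up to a multiple of
$(1,-1,\ldots,-1)$. So they divide the cube into at most $(k+1)m^k$
segments, and the conditional law of this coordinate of $H_p$ is uniform
on an interval whose size $L$ satisfies $\E[1/L]\le(k+1)/m$. Its
characteristic function has modulus at most $\min\{1,\pi/(L|\phi|)\}$.
By independence over $p$ and over the coordinates, the first factor has
second moment at most $\min\{1,\pi(k+1)/(m|\phi|)\}^{20}$.

Since $m|\phi|=2\pi|\kappa|/r^4$, summing over $k\le k_0$ gives
$\|\widehat\Phi(\phi)\|\le\Lambda M(1+|\kappa|)^{-10}$.
\end{proof}

For $|b|\le r'$, let
$\Psi_b\deq\sum_{z\in Mb+I}\Phi_z\big(X_1(B_{z+\cdot})\big)$. This
depends only on the array in the big cell $b$, so we view it as a
function on $\cC$.

\begin{lem} \label{lem:select}
Let $D\ge2$ and $j^{-4}\le\delta<s/2$. There is a set $\cB'\subset\cC$
with $|\cB'|\ge|\cC|e^{-\Lambda D\log D}$ on which every $\Psi_b$ is the
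sum of a constant and a function of width
$W_{s-2\delta}\le\Lambda\zeta D^{-\delta}$.
\end{lem}

\begin{proof}
Choose an array uniformly from $\cC$. For $x\in I$, let $F_x$ be
$X_1(B_{x+\cdot})$ minus the value of $X_1$ in the constant environment
$B^0$. By locality, $F_x\in E_0$. In the definition of width, merge the
spaces with $2^i\le N_\alpha<2^{i+1}$, and project each row orthogonally
onto $E_0$. This gives spaces $V_i\subset E_0$ and a decomposition
\[
F_x=\sum_{i\ge0}F_{x,i}\,,\quad F_{x,i}\in V_i\,,\quad
\dim V_i\le2^{i+1},\quad\|F_{x,i}\|\le C\zeta2^{-is},
\]
in which $F_{x,i}$ is a function of $F_x$. Put
\[
\widehat F_{i,\kappa}\deq\sum_{x\in I}
e^{-2\pi\sqrt{-1}\,\kappa\cdot x/G}\,(F_{x,i}-\E F_{x,i})\,.
\]
Within each residue class of $x$ modulo $2r+1$, the terms are
independent. For a fixed row, the Hilbert norm of the sum over one class
has mean at most $CM\zeta2^{-is}$. By the bounded differences
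inequality, it has Gaussian tails on the same scale. As there are at most
$2^{j^4}$ rows,
\begin{equation} \label{eq:sqrt}
\E\|\widehat F_{i,\kappa}\|\le\Lambda M\zeta2^{-is}\,.
\end{equation}
Give the space $\Theta_\kappa V_i$ the weight
$N_{i,\kappa}=C2^i(i+1)^2(1+|\kappa|)^3$; these weights are admissible.
By Lemma \ref{lem:linear} and \eqref{eq:sqrt},
\[
\E\sum_{i,\kappa}N_{i,\kappa}^{s-\delta}
\|\Theta_\kappa\widehat F_{i,\kappa}\|
\le\Lambda\zeta\sum_i(i+1)^22^{-i\delta}\sum_\kappa(1+|\kappa|)^{-7}
\le\Lambda\zeta\,.
\]
On at least half of $\cC$ the sum is at most twice its mean.

By Lemma \ref{lem:linear}, $\Psi_b$ is the sum of a constant, the terms
$\Theta_\kappa\widehat F_{i,\kappa}$ multiplied by phases, and at most
$M^2$ error terms, each of width at most $CM^{-10}\zeta$. So on that half
of $\cC$, each $\Psi_b$ minus a constant has width
$W_{s-\delta}\le\Lambda\zeta$. Apply Lemma \ref{lem:width}(v) for each of
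the $(2r'+1)^2$ values of $b$, and let $\cB'$ be a largest class in the
common refinement.
\end{proof}

\begin{rmk*}
Here the dimension matters. The factor $M$ in \eqref{eq:sqrt} is exactly
canceled by the factor $1/M$ in Lemma \ref{lem:linear}. On $\Z$ the same
computation loses $M^{1/2}$ at each level, and the induction below fails.
\end{rmk*}

\begin{proof}[Proof of Proposition \ref{prop:hide}]
For $j\ge J$ put
\[
D_j\deq\prod_{i=J}^j2^{i^3},\qquad
\delta_j\deq\frac{j^{5/2}}{\log_2D_j}\le\frac{4}{\sqrt j\,(j-J+1)}\,,
\]
and let $s_J=1$ and $s_{j+1}=s_j-2\delta_j$. Since
$\sum_{j\ge J}\delta_j\to0$ as $J\to\infty$, we may assume that all
$s_j\ge1/2$. Given a $(j,s_j)$-good system with blocks $\cB_j$, apply
Lemma \ref{lem:select} with $D=D_j$ and $\delta=\delta_j$. We claim that
the coarse system with blocks $\cB_{j+1}=\cB'$ is $(j+1,s_{j+1})$-good.

Condition (a) follows by optional stopping, with
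$u'(x,\tau)=(x+u(\tau))/M$. The number of types grows by a factor of at
most $M^2$.

For (b), let the {\em range} of $\gamma$ be the least $a\ge1$ such that
$z_{l+1}$, and all cells within $a_ir$ of $z_i$ for $i\le l$, lie in big
cells $b$ with $|b|\le ar'$. Let $X'_a$ be the sum of the $K_\gamma$ of
range $a$. This sequence is local. If $\gamma$ has range $a\ge2$, then
$|\gamma|+rA(\gamma)\ge(a-1)r'M$. Lemma \ref{lem:crude} therefore gives
\[
W_{s_j}(X'_a)\le M^9\exp\big(-(a-1)2^{j+2}\big)\le(\zeta')^a/10
\qquad(a\ge2)\,.
\]
In $X'_1$, the terms with $A(\gamma)\ge2$ have total width at most
$M^{-51}\le\zeta'/100$. The other terms add up to a constant plus the
restriction of $\sum_{|b|\le r'}\Psi_b$ to coarse displacements of size at
most $r'$. By Lemma \ref{lem:select}, this is a constant plus a function
of width
\[
W_{s_{j+1}}\le\Lambda\zeta2^{-j^{5/2}}\le\zeta'/100\,,
\]
because $\zeta/\zeta'\le\Lambda$. Now Lemma \ref{lem:center} yields (b).

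For (c), keep only the runs whose first $n$ steps use $Q_{2M}*U_{2M}$ and
whose later steps use $R^\circ$. A variable with law $U_{2M}$ is one with
law $U_M$ plus $M$ times an independent one with law $U_2$. The checks are
$M$-periodic, so these runs give a coarse kernel of the form $Q'*U_2$. By
\eqref{eq:survive}, its row sums are at least $1/2-4\zeta n/\beta$. By
Lemma \ref{lem:crude} with $l=0$, deleting from $Q'$ the displacements of
size at least $r'$ costs mass $o(1)$ as $j\to\infty$. This proves the
claim.

An element of $\cB_{j+1}$ is a $D_j\times D_j$ array of elements of
$\cB=\cB_J$. Let $h_J=\log|\cB|$ and $h_{j+1}=D_j^{-2}\log|\cB_{j+1}|$.
Then
\[
h_{j+1}\ge(1-16\cdot2^{-j})h_j-\Lambda D_j^{-1}\log D_j\,,
\]
so $\inf h_j\ge(1-\varepsilon)\log|\cB|$ if $J$ is large. Let $\Omega_j$
be the subshift of environments that can be cut, along some square grid,
into elements of $\cB_j$. These subshifts decrease, and $\Omega_j$ has
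entropy at least $h_j$. In any fixed box, $\Omega\deq\bigcap\Omega_j$ has
the same patterns as $\Omega_j$ for large $j$. Hence its entropy is at
least $\inf h_j$.

Finally, let $B\in\Omega$. By compactness we can choose its grids of all
levels to be nested. Run the walker in phases $j=J,J+1,\ldots$. In phase
$j$ she makes $2^jn$ steps of level $j$ with no checks, and then
continues with checks until she stops. At that point she has a type of
level $j+1$.

To bound the law of this phase from below, use $R^\circ$ for all steps,
and keep only the runs in which one of the first $2^j$ groups of $n$
steps uses $Q_{2M}*U_{2M}$. The mass lost is at most
$2^{-2^j}+2\zeta M^3$. In the runs kept, the cell after $2^jn$ steps is
uniform modulo $M$, independently of the words and the type. So the lower
bound, as a measure on the printed word and the new type, depends only on
the old type, and not on $B$ or the grids. Composing these lower bounds
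defines $\nu_\tau$, and the total mass lost is less than $\varepsilon$
for large $J$.
\end{proof}

\section{Proofs of Theorem \ref{thm:coins} and Theorem \ref{thm:colors}}
\label{sec:negative}

It remains to find good systems. With coins, the noise provides one at
once.

\begin{proof}[Proof of Theorem \ref{thm:coins}]
Take as cells the $2\times2$ squares of a grid, as blocks the $16$
patterns of biases $0$ and $\theta$, and as types the four positions in a
cell. One step of the system consists of $n_0$ steps of the walk and
prints the $n_0$ tosses. Let $K_0$ be the kernel when all coins are fair.
By the local central limit theorem, we can fix $n_0$ so that
$K_0\ge Q*U_2$, where $Q\ge0$ has row sums at least $1/2$.

Fix a large $J$. We have $R\ge(1-\theta)^{n_0}K_0$. The kernels
$X_1(B)=K(B)-K_0$ lie in a fixed finite-dimensional space, and their
norms tend to $0$ with $\theta$. By Lemma \ref{lem:center}, the system is
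$(J,1)$-good for small $\theta$. Apply Proposition \ref{prop:hide}.
\end{proof}

Without noise there is an obstacle. A path that goes straight between its
endpoints reveals the colors on its way, which makes $R$ vanish where
$K(B)$ does not. We will end a step only when the path has enough slack
to be imitated in every environment.

\begin{proof}[Proof of Theorem \ref{thm:colors}]
Let $\ell$ be large, and for convenience start the walk at $(\ell,\ell)$.
Our sceneries vanish off $2\ell\Z^2$, and $\xi(2\ell z)=\eta(z)$. The
coloring $\eta$ is made of $2\times2$ blocks on a fixed grid, each block
being one of the two checkerboard patterns. These two patterns form
$\cB$.

\medskip\noindent{\em Folding the walk.}
For $i=1,2$, let $\sigma^i_t$ be the distance from the $i$th coordinate
of $S_t$ to $2\ell\Z$, and let $2\ell Z^i_t$ be the last point of
$2\ell\Z$ visited by that coordinate. A {\em move of kind $i$} is a visit
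of $\sigma^i$ to $0$ such that $\sigma^i$ has visited $\ell$ since its
previous visit to $0$.

Given $\sigma=(\sigma^1,\sigma^2)$, the walk is recovered by choosing
independent fair signs whenever some $\sigma^i$ leaves $0$ or $\ell$.
Thus $Z^i$ changes only at moves of kind $i$. Given $\sigma$, its
increments at these moves are independent, with values $-1,0,1$ and
probabilities $\frac14,\frac12,\frac14$.

A {\em reading} is a time with $\sigma_t=(0,0)$. The record is
$\eta(Z_t)$ at readings and $0$ at all other times. A move is {\em loud}
if a reading occurs at it, or after it and before the next move.

Let $\Sigma$ consist of $\lceil\log\ell\rceil$ evenly spaced lattice
points of $\{\ell\}\times[0,\ell]$. Comparing expected numbers of visits,
by the local central limit theorem, gives two standard estimates.
\begin{itemize}
\item From a position where some $\sigma^i=\ell$, the probability of a
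reading within $b\ell^2$ steps ($b\ge1$) is at most $Cb/\log\ell$. Indeed,
the expected number of readings within $(b+1)\ell^2$ steps is at most
$Cb$, and a reading is followed on average by $c\log\ell$ others within
$\ell^2$ steps.
\item From any position, $\sigma$ hits $\Sigma$ within $2\ell^2$ steps
with probability at least $c$. Indeed, the expected number of visits is
at least $c|\Sigma|$, and it is at most $C(|\Sigma|+\log\ell)$ from a
start in $\Sigma$.
\end{itemize}

A {\em cycle} starts with $\sigma\in\Sigma$. It ends at the first time
when $\sigma\in\Sigma$, moves of both kinds have occurred, and the last
move of each kind is not loud. Every reading in a cycle belongs to a loud
move of the same cycle.

From any moment, the cycle ends within $C\ell^2$ steps with probability
at least $c$: it is enough to reach $\sigma^1=\ell$ and then, with no
reading, to make moves of both kinds and hit $\Sigma$. Successive moves
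of one kind are at least $c\ell^2$ steps apart with conditional
probability at least $1/2$. Also, before the first reading of each loud
move, and after all earlier readings, some $\sigma^i$ equals $\ell$. It
follows that, given the past, the number $N$ of moves and the number $k$
of loud moves in a cycle satisfy
\begin{equation} \label{eq:cycle}
\P[N\ge t]\le Ce^{-ct},\qquad\P[k\ge i]\le p^i,\qquad
\text{where }p\deq(\log\ell)^{-1/2}.
\end{equation}

\medskip\noindent{\em The system.}
Suppose that the first $t$ cycles contain $N_i$ moves of kind $i$ and $k$
loud moves, and that they change $Z$ by $\Delta$. Call them {\em
balanced} if $|\Delta_i|\le N_i/2-k$ for $i=1,2$. Since $N_i\ge t$,
\eqref{eq:cycle} and Hoeffding's inequality show that this fails with
probability at most $Ce^{-ct}$.

Test for balance after every $n_0$ cycles, and let $F$ be the total
number of tests that fail in an infinite run. We fix a large absolute
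constant $n_0$ such that $\E[16^F]\le C$. A step of the system runs the
walk and, at each successful test, stops with probability $1/2$. It
prints the path of $\sigma$ and the record. The cell is the $2\times2$
square containing $Z$. The type consists of the position of $Z$ in the
cell, the point $\sigma\in\Sigma$, and whether $\sigma^2$ has visited
$\ell$ since it was last at $0$.

Consider an outcome that has positive probability in some environment and
ends at test number $q$. Let $\P[\sigma,\Delta]$ be the probability of
its folded path and increment, with the stopping decisions ignored. We
claim that
\begin{equation} \label{eq:imitate}
R(\tau,\omega)\ge2^{-q}(3/16)^{2k}\,\P[\sigma,\Delta]\,.
\end{equation}

Fix any environment. At each loud move, prescribe the increment so that
$Z$ stays in its $2\times2$ square and has the required color. This is
possible because the block is a checkerboard. At the first non-loud move
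of kind $i$ after a string of loud moves of kind $i$, prescribe the
increment that returns $Z^i$ to its value before the string. Such a move
exists by the definition of a cycle. At most $2k$ increments are
prescribed. Each has conditional probability at least $1/4$, and they add
up to zero.

At least $N_i-2k\ge2|\Delta_i|$ increments of kind $i$ remain free, and
they must add up to $\Delta_i$. For $t$ increments this has probability
$b_t=4^{-t}\binom{2t}{t+\Delta_i}$, and $b_t\ge\frac34b_{t+1}$ when
$t\ge2|\Delta_i|$. Lastly, each of the $q$ tests gives the required
decision with probability at least $1/2$. This proves \eqref{eq:imitate}.

\medskip\noindent{\em The system is good.}
Let $K^{N,k}(B)$ be the part of $K(B)$ with $N$ moves, of which $k$ are
loud. Let $E_q$ be the event that these are the counts after $qn_0$
cycles. The conditional probability of reaching test $q$ is at most
$2^{F-q+1}$. So \eqref{eq:imitate}, with the Jensen and Cauchy--Schwarz
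inequalities, gives
\[
\|K^{N,k}(B)\|^2\le C^{k+1}\max_\tau\sum_q2^{-q}\,\E[4^F;E_q]
\le C^{k+1}\max_\tau\sum_q2^{-q}\,\P[E_q]^{1/2}.
\]
By \eqref{eq:cycle}, for a small absolute $\lambda>0$ and small $p$, the
counts in a single cycle satisfy
\[
\E[e^{\lambda N}p^{-k/4}]\le1+C\lambda+Cp^{1/4}\le2^{1/n_0}.
\]
Hence $\P[E_q]\le2^qe^{-\lambda N}p^{k/4}$, and
\[
\|K^{N,k}(B)\|\le Ce^{-\lambda N/4}(Cp^{1/16})^k .
\]
The kernel $K^{N,k}(B)$ is a linear combination of fixed kernels, indexed
by the initial position of $Z$ in its cell and by the sites and colors at
the $k$ loud moves. The successive distances between these sites add up
to at most $N$. So the number of indices is at most
\[
4e^{\lambda N/8}\Big(2\sum_{z\in\Z^2}e^{-\lambda|z|/8}\Big)^k .
\]
Therefore $W_1(K^{N,k})\le Ce^{-\lambda N/8}(Cp^{1/16})^k$.

Take the parameters $r$ and $\zeta$ of a large level $J$, and put
$\ell=\lceil\exp(\zeta^{-40})\rceil$, so that $p\le\zeta^{20}$. Let $K_0$
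be the sum of the $K^{N,0}$ with $N\le r$; it does not depend on $B$. Let
$X_a$ be the sum of all the other $K^{N,k}$ with $(a-1)r<N\le ar$. This
sequence is local. By Lemma \ref{lem:width}(iii),
\[
W_1(X_1)\le Cp^{1/16}\le\zeta/10\,,\qquad
W_1(X_a)\le Ce^{-c(a-1)r}\le\zeta^a/10\quad(a\ge2)\,.
\]
Lemma \ref{lem:center} gives condition (b) of Definition \ref{def:good}.
Condition (a) holds by optional stopping for $Z$, and because
$|T|\le8\lceil\log\ell\rceil\le2^{J^4}$.

For (c), use the outcomes with $q=1$, $k=0$ and $N\le r$. For these,
$R=\frac12\P[\sigma,\Delta]$ when $\Delta$ is balanced, and their folded
paths have total probability at least $3/4$. Since $N_i\ge n_0$ is large,
the conditional law of $\Delta$ on the balanced set dominates a measure
of mass $3/4$ that is constant on $2\times2$ squares of cells. This gives
(c), as $\frac12(\frac34)^2>\frac14$.

\medskip\noindent{\em Conclusion.}
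Run the walk until both coordinates have visited $2\ell\Z$, and then
until $\sigma\in\Sigma$. The probability of a reading during this initial
segment tends to $0$ as $\ell\to\infty$. After it, Proposition
\ref{prop:hide} applies, from whichever cell has been reached. The
sceneries corresponding to $\Omega$, translated so that the walk starts
at the origin, form a family invariant under $4\ell\Z^2$. Its entropy is
that of $\Omega$ divided by $(4\ell)^2$. For large $J$, all of their
record laws dominate one measure of mass $1-\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm (ii)}]
Take $\cF$ from Theorem \ref{thm:colors} with $\varepsilon<1$, invariant
under $q\Z^2$. By the variational principle \cite{Mis}, it carries a
measure $\mu$ of positive entropy that is ergodic under $q\Z^2$.
Translate a sample from $\mu$ by an independent uniform element of
$\{0,\ldots,q-1\}^2$. This gives a stationary ergodic scenery of positive
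entropy.

If it could be reconstructed, one function of the record would almost
surely give the equivalence class of $\mu$-almost every $\xi$. No two of
the record laws are mutually singular, so these classes would all
coincide. Then $\mu$ would be carried by a countable set, and its entropy
would be zero.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(i)} \label{sec:positive}

Fix a stationary ergodic scenery with law $\mu$ and entropy $h>3\log4$.
We first show that the record confines the walker to finitely many sites
of the scenery. As in \cite{LM02}, this uses words of logarithmic length
read along straight segments. It follows that the law of the future of
the record, given its past, is a finite mixture of the laws $\P^\xi_x$.
We then prove that such a mixture determines $\xi$. That step starts from
the linear approach to identifiability of Blackwell and Koopmans
\cite{BlK}.

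A word is {\em readable from $x$} if it is the sequence of colors along
some nearest-neighbor path starting at $x$. Recall that the scenery seen
from the walker, together with the future steps, is a stationary ergodic
process (Kakutani's random ergodic theorem).

\begin{lem} \label{lem:finite}
Almost surely, there are only finitely many $x$ such that
$(Y_0,\ldots,Y_{\lfloor|x|/4\rfloor})$ is readable from $x$.
\end{lem}

\begin{proof}
Let $n$ run over the powers of $2$. It is enough to show that, for large
$n$, the word $(Y_0,\ldots,Y_n)$ is not readable from any $x$ with
$|x|<8n$ and $x_2\le-4n$. The other three directions follow by rotating
the scenery.

Order $\Z^2$ by rows from bottom to top, and from left to right in each
row. Let $\iota(z)$ be minus the logarithm of the conditional probability
of the color $\xi(z)$, given all earlier colors. Then $\E\,\iota(z)=h$.
Choose $h'<h$ and $\alpha<1$ with $\alpha h'>3\log4$, and put
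$k=\lfloor\alpha\log_4n\rfloor$. Call $z$ {\em rich} if
\[
\iota(z+e_1)+\cdots+\iota(z+le_1)\ge h'l\quad\text{for all }l\ge l_0\,.
\]
By Birkhoff's theorem, rich sites have positive probability if $l_0$ is
large. So the walk visits them with positive frequency.

Given $\xi$, consider successive visits to rich sites that are at least
$k$ steps apart. They are followed by $k$ steps to the right
independently, each with probability $4^{-k}\ge n^{-\alpha}$. By
Borel--Cantelli, for all large $n$ such a straight run starts from a rich
site at some time $t\le n-k$.

If $(Y_0,\ldots,Y_n)$ is readable from $x$ as above, the colors of this
run also appear along a path of $k$ sites in
$\{z:|z|\le9n,\ z_2\le-3n\}$. There are at most $Cn^24^k$ such paths. Fix
one of them, and fix the walk. The path precedes the segment of the run
in our order, and the sites of the segment are consecutive. So the
probability that the colors agree and that the run starts at a rich site
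is at most $e^{-h'k}$. The expected number of straight runs is at most
$n4^{-k}$. Altogether the probability is at most $Cn^3e^{-h'k}$, which is
summable over powers of $2$.
\end{proof}

Extend the walk to negative times, with $S_0=0$, and put
$Y^-=(Y_0,Y_{-1},\ldots)$. The pair $(\xi,Y^-)$ has the same law as the
scenery and its record.

\begin{lem} \label{lem:predict}
Almost surely, the conditional law of $(Y_t)_{t\ge0}$ given $Y^-$ is a
finite convex combination of the laws $\P^\xi_x$.
\end{lem}

\begin{proof}
Let $F^*$ be the finite set given by Lemma \ref{lem:finite} for the
record $Y^-$. Fix $m$. Given $\xi(S_{-N}+\cdot)$ and
$Y_{-N},\ldots,Y_0$, each possible position $x$ of the walker at time $0$
has $|x|\le2N$, and $(Y_0,\ldots,Y_{-N})$ is readable from it. So the
conditional law of $(Y_0,\ldots,Y_m)$ is a mixture of the corresponding
marginals of $\P^\xi_x$, $x\in F^*$.

The mutual information of $\xi$ and $(Y_0,\ldots,Y_N)$ is at most the
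entropy of $(Y_0,\ldots,Y_N)$ given the walk. This is at most a constant
times the expected range, which is $o(N)$ by recurrence. By the chain
rule,
\[
I\big(\xi\,;\,Y_{N+1},\ldots,Y_{N+m}\mid Y_0,\ldots,Y_N\big)\to0
\]
along a subsequence. By stationarity and Pinsker's inequality, dropping
$\xi(S_{-N}+\cdot)$ from the conditioning above changes the conditional
law by $o(1)$ in mean along this subsequence. By martingale convergence,
the law of $(Y_0,\ldots,Y_m)$ given $Y^-$ is a mixture over $F^*$. Let
$m\to\infty$ and use compactness of the set of weights.
\end{proof}

Let $P$ be the transition operator of the walk on $\ell^2(\Z^2)$, and let
$D_a$ be multiplication by the indicator of $\{\xi=a\}$. For a Borel set
$A$ of infinite words, put $f_A(x)\deq\P^\xi_x(A)$. If $\vartheta$
denotes the shift on words, then
\begin{equation} \label{eq:act}
Pf_A=f_{\vartheta^{-1}A}\,,\qquad D_af_A=f_{A\cap\{y_0=a\}}\,.
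\end{equation}
Let $F_\xi(y)$ be the set of sites from which the infinite word $y$ is
readable.

\begin{lem} \label{lem:typical}
There is a constant $R_0$ such that $\mu$-almost every $\xi$ has the
following two properties.
\begin{enumeratei}
\item From every starting point, almost surely, $F_\xi(Y)$ is finite, and
the times $t$ at which $F_\xi(\vartheta^tY)$ lies within distance $R_0$
of $S_t$ have density greater than $0.9$.
\item The finitely supported functions $f_A$ span a dense subspace of
$\ell^2(\Z^2)$.
\end{enumeratei}
\end{lem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:finite}, stationarity and the
ergodic theorem.

For (ii), let $\Pi_\xi$ be the orthogonal projection onto the closed
span. By (i) it is nonzero. It is measurable in $\xi$, because one may
restrict $A$ to intersections of cylinders with the sets
$\{y:F_\xi(y)\subset[-n,n]^2\}$. It commutes with the self-adjoint
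operators $P$ and $D_a$, by \eqref{eq:act}. Its matrix has the form
$\Pi_\xi(x,x+v)=g_v(\xi(x+\cdot))$, where
$\sum_v\|g_v\|^2_{L^2(\mu)}\le1$.

Put $g(\phi)=\sum_vg_ve^{i\phi\cdot v}$, and let $T_e$ be translation by
$e$ on $L^2(\mu)$. Commutation with $P$ says that, for almost every
$\phi$,
\[
\sum_{e=\pm e_1,\pm e_2}e^{i\phi\cdot e}\,(T_e-1)\,g(\phi)=0\,.
\]
So the spectral measure of $g(\phi)$ is carried by the set of $\psi$ in
the torus with
\[
\cos(\phi_1+\psi_1)+\cos(\phi_2+\psi_2)=\cos\phi_1+\cos\phi_2\,.
\]
For each $\psi\ne0$, this equation holds only for a null set of $\phi$.
Apply Fubini's theorem to Lebesgue measure and a measure of maximal
spectral type. For almost every $\phi$, the spectral measure of $g(\phi)$
is carried by $\{0\}$. By ergodicity, each $g_v$ is a constant.

Commutation with the $D_a$ now forces $g_v=0$, unless $\xi$ has period
$v$. Positive entropy excludes nonzero periods, so $\Pi_\xi$ is the
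identity.
\end{proof}

\begin{prop} \label{prop:rigid}
Let $\xi$ and $\xi'$ have the two properties in Lemma \ref{lem:typical}.
Suppose that $\sum_x\pi(x)\P^\xi_x=\sum_x\pi'(x)\P^{\xi'}_x$ for finitely
supported probability vectors $\pi,\pi'$. Then $\xi$ and $\xi'$ are
equivalent.
\end{prop}

\begin{proof}
Call the common law $\nu$, and use primes for objects built from $\xi'$.
Each $\P^\xi_x$ and each $\P^{\xi'}_x$ is absolutely continuous with
respect to some shift of $\nu$. So under each of them, both $F_\xi$ and
$F_{\xi'}$ are almost surely finite. Call $A$ {\em bounded} if
$\bigcup_{y\in A}(F_\xi(y)\cup F_{\xi'}(y))$ is finite. Then the
functions $f_A$ with $A$ bounded still span a dense subspace, and so do
the $f'_A$.

For bounded $A$ we have $\ip{\pi}{P^tf_A}=\ip{\pi'}{P^tf'_A}$. Add these
identities for $t$ and $t+1$, multiply by $t$, and let $t\to\infty$. The
local central limit theorem gives $\sum_xf_A(x)=\sum_xf'_A(x)$. Apply
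this to the bounded set
\[
\{y:(y_t,\ldots,y_0)=(c_0,\ldots,c_t),\ \vartheta^ty\in A\}\,.
\]
By reversibility we get $\ip{f_E}{f_A}=\ip{f'_E}{f'_A}$ for the cylinder
$E$ defined by $c_0,\ldots,c_t$, and hence for every Borel set $E$. Thus
$f_A\mapsto f'_A$ extends to a unitary operator $U$ on $\ell^2(\Z^2)$. By
\eqref{eq:act},
\begin{equation} \label{eq:inter}
UP=PU\,,\qquad UD_a=D'_aU\,.
\end{equation}

We show next that, up to a lattice symmetry, $U$ commutes with
translations. Couple walks $S$ and $S'$, started from $\pi$ and $\pi'$,
so that they have the same record. The times that satisfy Lemma
\ref{lem:typical}(i) for both walks have lower density greater than
$0.8$. By the invariance principle and the Hewitt--Savage law, the times
that $S$ spends in any given open cone, outside any given bounded set,
have upper density $1$.

Hence, for any direction, there are sites $x_n\to\infty$ in that
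direction, sites $x'_n$, and bounded sets $A_n$, such that $f_n=f_{A_n}$
and $f'_n=f'_{A_n}$ are nonzero and are supported within $R_0$ of $x_n$
and $x'_n$ respectively. Indeed, let $A_n$ consist of the words $y$ for
which $F_\xi(y)$ and $F_{\xi'}(y)$ lie in these two balls. There are
countably many sets of this form, so those entered by the shifted record
almost surely have positive probability. Put $d_n=\max\{|x_n|,|x'_n|\}$.
Passing to a subsequence, assume that $x_n/d_n\to u$ and
$x'_n/d_n\to u'$.

Write $z_\pm=z_1\pm z_2$. For small $w\in\mathbb R^2$, let
\[
e_w(z)\deq\exp\big(z_+\operatorname{artanh}w_+
+z_-\operatorname{artanh}w_-\big)\,.
\]
Then $Pe_w=\varrho(w)e_w$, where
$\varrho(w)=[(1-w_+^2)(1-w_-^2)]^{-1/2}$. Fix a small $s>0$, and put
$t_n=\lfloor d_n/s\rfloor$, $w=su$ and $w'=su'$. In the coordinates
$z_\pm$, the transition probabilities are products of two binomial
probabilities. Taking ratios shows that along a subsequence, for suitable
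$\kappa_n,\kappa'_n>0$,
\[
P^{t_n}f_n/\kappa_n\to(1+b\chi)e_w\,,\qquad
P^{t_n}f'_n/\kappa'_n\to(1+b'\chi)e_{w'}
\]
pointwise. Here $\chi(z)=(-1)^{z_1+z_2}$ and $|b|,|b'|\le1$.

Let $g=f_A\ne0$ and $g'=f'_A$, with $A$ bounded. By \eqref{eq:inter},
\[
\ip{P^ig}{P^{t_n}f_n}=\ip{P^ig'}{P^{t_n}f'_n}\qquad(i\ge0)\,.
\]
Adding the cases $i=0$ and $i=1$ shows that $\kappa'_n/\kappa_n$ has a
limit $\kappa\in(0,\infty)$. In the limit, the two sides become
combinations of the geometric sequences $(\pm\varrho(w))^i$ and
$(\pm\varrho(w'))^i$. Comparing them gives
\begin{equation} \label{eq:laplace}
\varrho(w)=\varrho(w')\,,\qquad\ip{g}{e_w}=\kappa\ip{g'}{e_{w'}}\,,
\end{equation}
where $\kappa$ does not depend on $A$.

The first identity holds for all small $s$, so
$\{u_+^2,u_-^2\}=\{(u'_+)^2,(u'_-)^2\}$. Thus $u'$ is the image of $u$
under one of the eight symmetries of the lattice, and in particular
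$u\ne0$. One symmetry serves for infinitely many directions. After
applying its inverse to $\xi'$, we may assume that $u'=u$ for infinitely
many directions.

Let $g_1,g_2$ come from two bounded sets. By \eqref{eq:laplace}, the
analytic function
\[
w\mapsto\ip{g_1}{e_w}\ip{g'_2}{e_w}-\ip{g'_1}{e_w}\ip{g_2}{e_w}
\]
vanishes on segments leaving $0$ in infinitely many directions. So each
homogeneous term of its Taylor series vanishes, and $g_1*g'_2=g'_1*g_2$.
Fix $g_1\ne0$. By density, $g_1*Ug=g'_1*g$ for all $g\in\ell^2(\Z^2)$.
Convolution with $g_1$ is injective on $\ell^2(\Z^2)$, so $U$ commutes
with translations.

Choose $v$ such that $U(x+v,x)$, which does not depend on $x$, is
nonzero. The second identity in \eqref{eq:inter} gives
$\xi'(x+v)=\xi(x)$ for all $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm (i)}]
Given $Y^-$, draw $\xi$ and $\xi'$ independently from the conditional law
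of the scenery. By Lemmas \ref{lem:predict} and \ref{lem:typical}, they
almost surely satisfy the hypotheses of Proposition \ref{prop:rigid}, so
they are equivalent. Hence the conditional law of the scenery is carried
by one equivalence class, which is countable. Output its heaviest atom,
breaking ties lexicographically. This is a measurable function of $Y^-$
that is almost surely equivalent to the scenery. Apply the same function
to the forward record.
\end{proof}

\section{Unsolved Problems} \label{sec:open}

Theorem \ref{thm:main} leaves several questions open.
\begin{enumerate}
\item What is the value of $h_c$? The conjecture in \cite{LMM} suggests
that $h_c\le\log4$. The constant $3\log4$ enters our proof only through
Lemma \ref{lem:finite}.
\item The entropy obtained in Theorem \ref{thm:colors} is very small. Can
an ergodic two-color scenery that cannot be reconstructed have entropy
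close to $\log2$? Theorem \ref{thm:coins} gives such examples when the
noise is strong.
\item The example in Theorem \ref{thm:main}(ii) is built on a hierarchy
of periodic grids. Is there an example that is mixing, or even isomorphic
to a Bernoulli shift?
\end{enumerate}

\end{document}
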